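# Conformal invariance of the self-dual random bond Ising model at every disorder strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising model on the square lattice with i.i.d. ferromagnetic couplings whose law is self-dual and bounded away from $0$ and $\infty$. The law is fixed and the disorder is not assumed to be weak. We prove that, in probability with respect to the environment, quenched crossing probabilities converge to those of the homogeneous critical model, uniformly over topological rectangles, and that quenched FK interfaces converge to $\mathrm{SLE}_{16/3}$. The proof is non-perturbative. Its starting point is that the influences of the couplings on a fermionic observable are, up to bounded factors, the inradii of an $s$-embedding. Differentiability of the origami map of this embedding then forces the disorder to average out.

## 1. Introduction

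### 1.1. General context

The critical planar Ising model has a conformally invariant scaling limit [Smi, CS, CDHKS]. Whether this survives when the couplings are independent random variables is the borderline case of the Harris criterion [Har]. The physics prediction [DD, Shan, Shal] is that disorder is marginally irrelevant, with an effective variance of order $1/\log n$ at scale $n$. This prediction comes from an expansion in the disorder, so it does not address strong disorder.

Mahfouf [Mah25] proved convergence to $\mathrm{SLE}_{16/3}$ when the standard deviation of the couplings in a box of size $n$ is $n^{-1/3-\alpha}$, by deforming Chelkak's $s$-embeddings [Che]. See [AM] for other random-cluster models. His first open question concerns a fixed law: each coupling takes one of two arbitrary positive values with probability $1/2$.

Fixed but sufficiently weak disorder was treated recently. Convergence to $\mathrm{SLE}_{16/3}$ for symmetric two-valued laws is obtained in [OA1], and convergence of spin interfaces to $\mathrm{SLE}_3$ for bounded laws in [OA2]. Here we remove the smallness assumption for FK interfaces, for every bounded self-dual law. We do not use [OA1, OA2].

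### 1.2. Definition of the model and the self-duality condition

Colour the vertices of $\mathbb Z^2$ black and white as a checkerboard. Unit squares are called *quads* and unit edges *corners*. Each quad $z$ has a black and a white diagonal, and these diagonals form two dual square lattices. Given angles $\theta_z\in(0,\pi/2)$, spins sit on black vertices and interact with couplings
$$\tanh J_z=\tan(\theta_z/2).$$
The Kramers–Wannier dual model sits on white vertices and has angles $\pi/2-\theta_z$. We write $\phi$ for the FK measures with cluster weight $2$ and edge parameters $1-e^{-2J_z}$.

**Assumption.** Under $\mathbf P$ the angles are i.i.d. and non-constant. Their law is supported in $[\theta_0,\pi/2-\theta_0]$ for some $\theta_0>0$ and is invariant under $\theta\mapsto\pi/2-\theta$.

This includes fair couplings $\beta J_1,\beta J_2$, for any $J_1\ne J_2$, at the unique $\beta$ with $\sinh(2\beta J_1)\sinh(2\beta J_2)=1$.

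A *discrete domain* is a simply connected union of quads and half-quads, possibly with slits. Its boundary consists of black paths (*wired arcs*) and white paths (*free arcs*), joined by corners. A *Dobrushin domain* has two arcs. A *topological rectangle* $Q$ has four, and its two wired arcs $A,B$ are wired separately, so that $\phi_Q(A\leftrightarrow B)=\langle\sigma_A\sigma_B\rangle$. Define $\xi(Q)\in(0,1)$ by mapping $Q$ conformally onto $\mathbb H$, with $B$ sent to $[-1,1]$ and $A$ to $\mathbb R\setminus(-1/\xi,1/\xi)$.

### 1.3. Main results

Let $\mathcal R_n^\varepsilon$ be the set of topological rectangles in $B(0,n/\varepsilon)$ containing a point which is at distance at least $\varepsilon n$ from the boundary, and from which each arc has harmonic measure at least $\varepsilon$.

**Theorem 1.1.** *For every $\varepsilon>0$,*
$$\sup_{Q\in\mathcal R^\varepsilon_n}\Big|\phi_Q(A\leftrightarrow B)-\sqrt{\xi(Q)}\Big|\xrightarrow[n\to\infty]{}0\qquad\text{in }\mathbf P\text{-probability.}$$

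The limit is the Chelkak–Smirnov formula [CS], written for separately wired arcs. The rectangles may be rough and may depend on the environment.

Now let $(\Omega,a,b)$ be a Jordan domain with two marked boundary points. Let $\Omega_n$ be Dobrushin domains such that $\partial\Omega_n/n$ converges uniformly to $\partial\Omega$ as a curve, together with the marked points. Let $\gamma_n$ be the FK interface in $\Omega_n$.

**Theorem 1.2.** *The conditional law of $\gamma_n/n$ given the environment converges in $\mathbf P$-probability to chordal $\mathrm{SLE}_{16/3}$ in $(\Omega,a,b)$. Here curves carry the uniform distance modulo reparametrisation, and their laws the weak topology.*

In the two-valued case, both theorems persist by contiguity when the probability $1/2$ is replaced by $1/2+M/n$, for any fixed $M$. In the homogeneous model a shift of this order produces a massive limit.

### 1.4. Novelty of the approach

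Let $H(v)$ be the primitive of the square of the FK observable. We show in Section 3 that, for arbitrary weights, the derivatives $\partial H(v)/\partial\theta_z$ are comparable to the inradii of the quads of an $s$-embedding of bounded area. The sum of their squares is therefore bounded. By Talagrand's inequality, $H(v)$ concentrates as soon as the expected sum of the derivatives is $o(n)$. The argument of [CCFS] gives only $O(n)$.

Suppose this sum is of order $n$ at infinitely many scales, so that $H$ fluctuates at each of them. At a very large such scale, a positive fraction of the quads of the embedding are non-degenerate. The origami map is Lipschitz, hence almost affine around these quads at all but boundedly many smaller scales. Where it is almost affine, the model is conformally invariant in the coordinates of the embedding, and a certain increasing function of the couplings does not fluctuate. This contradiction is the content of Section 6. Section 7 identifies the resulting deterministic limit.

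### 1.5. Related works and open questions

We rely on the $s$-embedding formalism of [Che] and on the random walk estimates of [CLR]. The crossing and convergence theorems of [Che, Mah23, CW] assume a microscopic non-degeneracy that we cannot verify for our embeddings. Section 5 avoids it by a viscosity argument in the style of [BS]. Crossing bounds at self-dual random points go back to [CSh]. Those of Section 4 use the RSW theorem of [KST].

Our argument gives no rate, so it does not reach the predicted logarithmic corrections. It also does not cover strong disorder without self-duality, or dilution.

Throughout, constants $c,C>0$ may depend on the law of the angles. Discs and rectangles are discretised up to a few lattice steps.

## 2. Notations and reminders on the s-embedding formalism

### 2.1. Effective couplings

For a finite ferromagnetic graph $G$ and disjoint vertex sets $A,B$, contract $A$ and $B$ and set
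$$m_G(A,B)=\langle\sigma_A\sigma_B\rangle,\qquad J_G(A,B)=\operatorname{artanh}m_G(A,B).$$
By Griffiths' inequalities, these quantities increase with $A$, $B$ and the couplings. If $C$ separates $A$ from $B$, they satisfy the *series bound* $m(A,B)\le m(A,C)\,m(C,B)$. If $G$ is planar and $A,B$ are boundary arcs, duality gives
$$m(A,B)=e^{-2J^*},\tag{2.1}$$
where $J^*$ is the dual effective coupling between the two complementary arcs.

**Lemma 2.1.** *One has $J(A,B\cup B')\le J(A,B)+J(A,B')$. If $A,C,B,D$ are boundary arcs of a planar graph, in this cyclic order, then $m(A,D)\ge m(A,B)\,m(C,D)$.*

*Proof.* Put fields $h\ge0$ outside $A$ and let $f(h)=\frac12\log(Z^+(h)/Z^-(h))$, where $\pm$ is the spin of $A$. Then $f(0)=0$ and $J(A,B)=f(\infty\cdot1_B)$. It suffices to show that $2\partial_x\partial_yf=\mathrm{Cov}^+(\sigma_x,\sigma_y)-\mathrm{Cov}^-(\sigma_x,\sigma_y)$ is non-positive.

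We use the variables of Ellis and Monroe [EM]. Take independent copies $\sigma^1,\sigma^2$ with $\sigma_A=+$ and $\sigma^3,\sigma^4$ with $\sigma_A=-$, and set
$$\alpha,\beta=\tfrac12\big[(\sigma^1+\sigma^2)\pm(\sigma^3+\sigma^4)\big],\qquad\gamma,\delta=\tfrac12\big[(\sigma^3-\sigma^4)\pm(\sigma^1-\sigma^2)\big].$$
In these variables all couplings and fields are non-negative. Single-site moments vanish unless the four exponents have the same parity, and $\alpha\beta\gamma\delta=\frac14(\sigma^1\sigma^2-\sigma^3\sigma^4)^2\ge0$. Expanding the exponential shows that all moments are non-negative. In particular $\mathrm{Cov}^--\mathrm{Cov}^+=\langle\gamma_x\delta_y+\delta_x\gamma_y\rangle\ge0$.

For the second claim, the dual arc running from $A$ to $D$ is the union of those from $A$ to $B$ and from $C$ to $D$. Apply the first claim to the dual model, then monotonicity and (2.1). ∎

### 2.2. Fermions and the comparison principle

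We follow [Che, Section 2]. Everything here makes sense for the quads of an arbitrary planar graph.

Consider the double cover of the corners that branches around all quads and vertices. Around a quad $z$, give the lifted corners angles $\varphi_c$ which increase by $\theta_z$ at black vertices and by $\pi/2-\theta_z$ at white ones. A *solution* is a real spinor $X$ such that, around each quad,
$$X(c)=\langle x_z,e^{i\varphi_c}\rangle\quad\text{for some }x_z\in\mathbb R^2.\tag{2.2}$$
This is the three-term propagation equation. Half-quads have angle $\pi/2$ on wired arcs and $0$ on free arcs, and their two corners carry equal values. Vertices off the boundary are called *interior*.

Two solutions define a function $H_{XY}$ on vertices, up to a constant, by $H_{XY}(v^\bullet)-H_{XY}(v^\circ)=X(c)Y(c)$ for $c=(v^\bullet v^\circ)$. It is constant on each arc. We call $H_X:=H_{XX}$ the *primitive* of $X$. Exchanging colours replaces $\theta$ by $\pi/2-\theta$ and $H$ by $-H$.

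Let $v,v'$ be the black vertices of $z$, and let $\alpha,\beta$ be the values of $X$ at the two consecutive corners of $z$ at $v$. From (2.2),
$$H_X(v')-H_X(v)=\frac{\cos\theta_z}{\sin^2\theta_z}\big[(\alpha^2+\beta^2)\cos\theta_z-2\alpha\beta\big].\tag{2.3}$$
If $\alpha\beta\le0$, we say that $X$ *changes sign at $v$ in $z$*, and that the step $v\to v'$ is *ascending*. A nowhere vanishing solution changes sign exactly once in each quad, and an odd number of times at each interior vertex.

From an interior black vertex, either some ascending step increases $H_X$ strictly, or $X$ vanishes around it and all steps are ascending. So an ascending path leads from it to the boundary. Symmetrically, white vertices have *descending* paths. For a descending step $w\to w'$ in $z$ and a black vertex $v$ of $z$, the dual of (2.3) gives
$$H_X(w)\ge\sin^2\theta_z\,H_X(v)+\cos^2\theta_z\,H_X(w').\tag{2.4}$$

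For equal weights, the next lemma is the comparison principle of [Che, Section 2], due to Park.

**Lemma 2.2.** *Let $X,X'$ be solutions for angles $\theta,\theta'$. Let $V$ be a finite set of vertices, interior for both, around which $\theta\le\theta'$. Then the maximum of $H_X-H_{X'}$ on $V$ is at most its maximum on the vertices outside $V$ that share a quad with $V$.*

*Proof.* Multiplying $X'$ by a number close to $1$, we may assume that $|X(c)|=|X'(c)|$ only when both vanish. If the claim fails, some maximiser $v\in V$ is joined by a corner to a non-maximiser. By colour symmetry we may take $v$ black.

Then $|X|\ge|X'|$ around $v$, and $X$ does not vanish identically there. So $X$ changes sign at $v$ in a full quad, with $(\alpha,\beta)\neq0$. By (2.3), $H_X-H_{X'}$ is strictly larger at the opposite vertex, a contradiction. ∎

Now take a finite connected planar graph with a marked corner, between a black vertex $A$ and a white vertex $A^*$. Cut this corner into two copies $a,b$. Contracting the arcs of a Dobrushin domain gives such a graph.

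The Kadanoff–Ceva correlator $X(c)=\langle\chi_c\chi_a\rangle$ is a solution with $X(a)=1$ [CCK, Che]. It is the only one, by Lemma 2.2. We call its primitive the *Dobrushin function* $H$. It satisfies
$$H(A^*)=0\le H\le1=H(A),\qquad H(B)=m(A,B)^2\ \text{ for black }B\text{ adjacent to }A^*.\tag{2.5}$$
A topological rectangle also has a Dobrushin function: contract $B$ to an interior vertex and let both free arcs form $A^*$.

Write $\partial_z=\partial/\partial\theta_z$.

**Lemma 2.3.** *One has $\partial_zH(v)\ge0$. When $\theta_z$ varies in $[\theta_0,\pi/2-\theta_0]$, this derivative changes by at most a bounded factor.*

*Proof.* Monotonicity follows from Lemma 2.2. Let $x=e^{-2J_z}$. In the low-temperature expansion, each $X(c)$ is an affine function of $x$ divided by $1+\zeta x$, where $\zeta\in[0,1]$ by Griffiths' inequality. So $H(v)$ is a quadratic polynomial in $x/(1+\zeta x)$, monotone for $x\in[0,1]$. Its derivative is affine and of constant sign on that interval, hence comparable to a constant on compact subintervals. ∎

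### 2.3. S-embeddings

Given two solutions, set
$$\mathcal X=X+iY,\quad\mathcal S=H_X-H_Y+2iH_{XY},\quad\mathcal Q=H_X+H_Y,\quad W_z=\det(x_z,y_z).$$
Extend primitives to the centre of each quad by
$$H_X(v)-H_X(z)=\alpha\beta\cos\theta_z,\tag{2.6}$$
with the notation of (2.3), and then affinely on the four triangles of the quad. We recall the following facts from [Che, Section 2].

If $W_z\ne0$, then $\mathcal S$ maps $z$ onto a tangential quadrilateral of inradius $r_z=|W_z|\sin\theta_z\cos\theta_z$. Its orientation is given by the sign of $W_z$, and its half-angles are the increments of $\arg\mathcal X$. The triangle based on $c$ has area $r_z|\mathcal X(c)|^2/2$, and on it the origami map $\mathcal Q$ has gradient $\mathcal X(c)^2/|\mathcal X(c)|^2$ in the $\mathcal S$-plane. Summing over the four triangles,
$$\text{area}=r_z(|x_z|^2+|y_z|^2),\qquad|\text{mean of }\nabla\mathcal Q|^2=1-\frac{4W_z^2}{(|x_z|^2+|y_z|^2)^2}.\tag{2.7}$$

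The embedding is *proper* if all $W_z\neq0$ and $\mathcal S$ is injective. We then view $\mathcal Q$ as a function on the $\mathcal S$-plane. A change of $(X,Y)$ in $SL_2(\mathbb R)$ acts on $(\mathcal S,\mathcal Q)$ as a Lorentz transformation.

## 3. The s-embedding drawn by the influences

This section is deterministic, apart from its final corollary.

**Proposition 3.1.** *Let $H=H_X$ be the Dobrushin function of a planar graph with angles in $[\theta_0,\pi/2-\theta_0]$. Let $v$ be an interior black vertex and $\tau=H(v)$. Then*
$$\sum_z(\partial_z\tau)^2\le C\tau^2\log(e/\tau).\tag{3.1}$$
*Moreover, remove the edges on which the function $\tau$ does not depend, and assume the angles are generic. There is a multivalued solution $Y$ with $|W_z|=\frac12\partial_z\tau$, and a branch of it on each of the regions $\{H>\tau\}$ and $\{H<\tau\}$, with the following properties.*

1. *The map $T=(H_X,H_{XY})$ sends each region homeomorphically onto a triangle in $[0,1]^2$.*
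2. *On each region $\mathcal S$ is injective, $|\mathcal S|\le C$, and $|\Delta\mathcal Q|\le|\Delta\mathcal S|$ between any two points.*
3. *Using on each quad the branch at its centre, $\sum_z|W_z|(|x_z|^2+|y_z|^2)\le C$.*

*Proof.* An edge with $\partial_z\tau\equiv0$ can be deleted, or contracted if it is a bridge. By analyticity, generic angles then satisfy $\partial_z\tau>0$ for all $z$. They also satisfy $X(c)\ne0$ for all $c$, because $|X|\equiv1$ when the angles are $\pi/2$ on a spanning tree and $0$ elsewhere. By continuity it suffices to prove (3.1) for such angles.

**Step 1: Construction of $Y$.** Set $W_z=\frac12\partial_z\tau$. We look for $Y=\rho X$. For consecutive corners $c,c'$ of $z$, the relation $\det(x_z,y_z)=W_z$ means
$$\rho(c')-\rho(c)=W_z\,\frac{\sin(\varphi_{c'}-\varphi_c)}{X(c)X(c')}.\tag{3.2}$$
These increments sum to zero around each quad.

To sum them around a vertex $u$, vary the single value $H(u)$. The square roots of the new increments of $H$ form a solution for new angles. Indeed, indexing the corners of $z$ by $\varphi$, (2.2) reads
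$$\theta_z=\arctan(X_{\pi/2}/X_0)-\arctan(X_{\theta_z+\pi/2}/X_{\theta_z})\pmod\pi.$$
Differentiating, for the corners $c,c'$ of $z$ at $u$,
$$\frac{\partial\theta_z}{\partial H(u)}=-\frac{\sin(\varphi_{c'}-\varphi_c)}{2X(c)X(c')}.$$
By the chain rule, the increments (3.2) around $u$ sum to $-\partial\tau/\partial H(u)$. By uniqueness, $\tau=(H(v)-H(A^*))/(H(A)-H(A^*))$. So, up to a common sign, the sum is $1$ at $v$, $-\tau$ at $A$, $-(1-\tau)$ at $A^*$, and $0$ elsewhere. This defines $Y$, with $Y(a)=0$ and monodromy $\pm X$ around $v$.

**Step 2: Local injectivity.** By Euler's formula there are as many quads as interior vertices. So $X$ changes sign exactly once at each interior vertex, and never at $A$ or $A^*$. This type of count appears in [GGT].

Since all $W_z$ are positive, $\arg\mathcal X$ turns by exactly $\pi$ around each interior vertex other than $v$. Hence $\mathcal S$ is a local homeomorphism away from $v$. So is $T=\frac12(\operatorname{Re}\mathcal S+\mathcal Q,\operatorname{Im}\mathcal S)$, because $X\ne0$ makes $\operatorname{Re}\mathcal S+\mathcal Q$ strictly increasing in the horizontal direction.

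**Step 3: The two triangles.** Write $(t,s,k)=(H_X,H_{XY},H_Y)$. The function $t$ has no interior local extremum. Away from $v$ this follows from Step 2, and at $v$ from the sign change there. So each level set of $t$ is a single arc from $a$ to $b$, along which $s$ is strictly monotone.

On both regions choose the branch with $Y(a)=0$, and take $s=k=0$ on $a$. Replacing $Y$ by $-Y$ if needed, Step 1 gives $\rho(b)=-\tau$ on the upper region and $\rho(b)=1-\tau$ on the lower one. Along $b$ one has $ds=\rho\,dt$ and $dk=\rho^2dt$. The images of the two regions are therefore
$$\{\tau<t<1,\ 0<s<\tau(1-t)\}\quad\text{and}\quad\{0<t<\tau,\ 0<s<(1-\tau)t\}.$$
On their slanted sides, $k=-\tau^2(1-t)$ and $k=(1-\tau)^2t$ respectively. On the level $t=\tau$ the two branches agree between $a$ and $v$, and differ by $\pm X$ between $v$ and $b$. So $s$ is continuous across this level, and $k$ jumps by at most $2\tau$.

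On the triangle based on a corner $c$, the primitive of $Y-\rho(c)X$ is constant by (2.6). Extending $\rho$ by the value $\rho(c)$ on that triangle, this says
$$dk=2\rho\,ds-\rho^2dt.$$
Hence $dt\,dk\le ds^2$. Integrating along a straight segment of the $(t,s)$-plane gives $\Delta t\,\Delta k\le(\Delta s)^2$, which is the inequality $|\Delta\mathcal Q|\le|\Delta\mathcal S|$. Injectivity of $\mathcal S$ then follows from that of $T$.

Comparing with the point $(\tau,0)$ gives $k\le2\tau^2/t$ for $t\ge2\tau$. Since $\partial_tk=-\rho^2$, we obtain $|k|\le C\tau$ and, for every $s$,
$$\int\rho^2dt\le C\tau,\qquad\int_{t\ge t_0}\rho^2dt\le C\tau^2/t_0\quad(t_0\ge2\tau).\tag{3.3}$$

**Step 4: Summation.** The $T$-image of the triangle based on $c$ has area $r_zX(c)^2/4$. So, for a fixed branch,
$$\iint_zdt\,ds=\tfrac12r_z|x_z|^2,\qquad\iint_z\rho^2dt\,ds=\tfrac12r_z|y_z|^2.$$
On a quad, $\rho$ differs by at most $1$ from the branch at the centre. Property 3 follows from (3.3).

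Let $\omega(t)=\max(1,t/\tau)$. Since $0\le s\le\tau$, summing (3.3) over dyadic values of $t_0$ gives
$$\iint(\omega^{-1}+\omega\rho^2)\,dt\,ds\le C\tau^2\log(e/\tau).$$
Let $t_z$ be the maximum of $t$ on $z$. By (2.3), (2.6) and $H\ge0$, one has $t\ge2ct_z$ at the centre and at both black vertices. So $\{t\ge ct_z\}$ covers a fixed fraction of each of the four triangles. Either this set avoids the level $\tau$, or $\omega\le C$ on $z$. In both cases
$$W_z^2\le Cr_z|x_z||y_z|\le Cr_z\Big(\frac{|x_z|^2}{\omega(t_z)}+\omega(t_z)|y_z|^2\Big)\le C\iint_z(\omega^{-1}+\omega\rho^2)\,dt\,ds.$$
Summing over $z$ proves (3.1). ∎

**Corollary 3.2.** *Let $J$ be the effective coupling between two boundary arcs of a planar graph with i.i.d. angles as above. Then $\mathbf P(J\le\frac1{10}\mathbf EJ)\le Ce^{-c\mathbf EJ}$, and hence $\mathbf Ee^{-2J}\le Ce^{-c\mathbf EJ}$.*

*Proof.* Apply (3.1) to the dual graph, with $\tau=e^{-4J}$. By Lemma 2.3, the squared oscillations of $\sqrt{1+4J}$ in the individual angles have a bounded sum, in every environment. By [BLM, Theorem 6.7], this variable has Gaussian tails around its mean. ∎

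## 4. A priori estimates in the random environment

### 4.1. Crossing estimates

In this subsection only, we identify the black lattice with $\mathbb Z^2$ and set $\Lambda_n=[-n,n]^2$. Averaged FK measures are positively associated, by the FKG and Harris inequalities.

We use [KST, Theorem 1]: for a positively associated measure invariant under the symmetries of $\mathbb Z^2$, if a rectangle is crossed in the short direction with probability $x$, it is crossed in the long direction with probability at least $\psi(x)$. The homeomorphism $\psi$ depends only on the aspect ratio. It is constructed in [KST] from finitely many gluings and square-root tricks, so that $\psi(x)\ge cx^C$. We need this bound in Step 3.

**Proposition 4.1.** *One has $\sup_n\mathbf EJ(\Lambda_n,\partial\Lambda_{2n})<\infty$.*

*Proof.* Let $g(n)$ be the mean effective coupling between the long sides of an $n\times4n$ rectangle. Lemma 2.1 gives
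$$\mathbf EJ(\Lambda_n,\partial\Lambda_{2n})\le4g(n),\qquad g(N)\le C\tfrac Nn\,g(n)\quad(N\ge2n).\tag{4.1}$$
So it suffices to bound $g$. Set
$$\pi(r)=\mathbf E\phi^1_{\Lambda_r}(0\leftrightarrow\partial\Lambda_r),\qquad w(r,n)=\mathbf E\,m(\Lambda_r,\partial\Lambda_n).$$

**Step 1: Regularity of $\pi$.** The averaged infinite-volume wired measure dominates its dual. By [KST], it has an open circuit in $\Lambda_{2r}\setminus\Lambda_r$ with probability at least $c$.

To connect $0$ to $\partial\Lambda_n$, combine the events $\{0\leftrightarrow\partial\Lambda_{4r}\}$ and $\{\Lambda_{2r}\leftrightarrow\partial\Lambda_n\}$ with a circuit in $\Lambda_{4r}\setminus\Lambda_{2r}$. Bound the first event from below by conditioning on the outermost circuit in $\Lambda_{8r}\setminus\Lambda_{4r}$, and the second by conditioning on the innermost circuit in $\Lambda_{2r}\setminus\Lambda_r$. The FKG and Harris inequalities give
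$$\pi(n)\ge c\,\pi(8r)\,w(r,n)\qquad(n\ge8r).\tag{4.2}$$

Next, wire the upper half of $\partial\Lambda_{2Kr}$ and leave the lower half free. The interface meets the vertical axis in some box of radius $r$. From that box start an open path to the wired arc and a dual-open path to the free arc. These two events are negatively correlated, so self-duality gives
$$1\le C\,w(r,Kr)\sum_{j\le K}w(r,jr).$$
This is incompatible with $w(r,jr)\le M/j$ for all $j\le K$, once $K$ is large in terms of $M$. Taking $M$ large in (4.2), we find for every $r$ a bounded $j>8$ with $jr\,\pi(jr)\ge2\cdot8r\,\pi(8r)$. By iteration, $r\pi(r)\le C(r/n)^c\,n\pi(n)$ for $r\le n$. In particular,
$$\pi(n)\le C\pi(3n),\qquad\sum_{y\in\Lambda_n}\pi(|y|/3)^2\le Cn^2\pi(n)^2.\tag{4.3}$$

**Step 2: Short crossings with free boundary conditions.** Assume that $g=g(n)$ is large, and put $\ell=ng^{-2/3}$. This is large too, because $g\le Cn$.

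By Lemma 2.1, some interval of length $\ell/8$ on a long side of the rectangle has mean coupling at least $cg^{1/3}$ with the opposite side. Corollary 3.2 gives $w(\ell/8,n)\ge c$. So $\pi(\ell)\le C\pi(n)$ by (4.2).

Work in $\Lambda_{2n}$ with free boundary conditions. Let $M=\sum_{x\in\Lambda_n}\sigma_x$ and $\chi=\langle M^2\rangle$. Let $u$ be the probability of an open circuit around $\Lambda_n$, and let $\mu$ be the mean of $M$ under plus boundary conditions. The GHS inequality gives $\langle e^{hM}\rangle\le e^{h^2\chi/2}$. Conditioning on the outermost circuit and on its spin, Jensen's inequality gives $\langle e^{hM}\rangle\ge\frac u2e^{h\mu}$. With $h=\mu/\chi$,
$$\mu^2\le2\chi\log(2/u).\tag{4.4}$$

We estimate each term.

- By (4.3) and the Paley–Zygmund inequality, $\mu\ge cn^2\pi(n)$ with probability at least $c$.
- By duality and (4.1), $\mathbf E\log(2/u)\le Cg$.
- Pairs at distance at most $10\ell$ contribute to $\chi$ a variable of mean at most $Cg^{-4/3}n^4\pi(n)^2$.
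- Let $E$ be the event that some open path has diameter at least $4\ell$. Conditioning outside the $\ell$-boxes around the two points, the other pairs contribute at most $\phi^0_{\Lambda_{2n}}(E)$ times a variable of mean at most $Cn^4\pi(n)^2$.

Markov's inequality and (4.4) now give $\phi^0_{\Lambda_{2n}}(E)\ge c/g$ with probability at least $c$. By a union bound, some $\ell\times C\ell$ rectangle is crossed in the short direction with averaged probability at least $g^{-3}$.

**Step 3: Long crossings.** Cut the plane along each horizontal and each vertical dual line, independently with probability $1/n$, and take the free measure in every cell. The averaged measure is invariant and positively associated. With probability at least $c$, no line meets $\Lambda_{2n}$. By Step 2 and [KST], a $2\ell\times\ell$ rectangle is crossed in the long direction with probability at least $g^{-C}$.

The cells meeting this rectangle stay in $\Lambda_{Dn}$, except with probability $Ce^{-cD}$. For $D=C'\log g$, the same crossing therefore has probability at least $g^{-C}/2$ under $\mathbf E\phi^0_{\Lambda_{Dn}}$.

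Let $N=4Dn$. Glue $O(N/\ell)$ such crossings along the middle of a $4N\times N$ rectangle with wired short sides. By (2.1) and Corollary 3.2,
$$g^{-CN/\ell}\le Ce^{-cg(N)},\qquad\text{so that}\qquad g(N)\le Cg^{2/3}\log^2g\le g.$$

Fix a large $G$ and suppose $g(n)\le G$. Either the last bound applies and $g(N)\le G$, or $g(n)$ is below a fixed constant and $g(2n)\le G$. So consecutive scales with $g\le G$ have bounded ratios, and (4.1) concludes. ∎

### 4.2. Equicontinuity of primitives

Let $J^\bullet,J^\circ$ be the effective couplings of the two colours across $\{\frac43r<|w-x|<\frac53r\}$, and set
$$\kappa(x,r)=\exp(-4\max(J^\bullet,J^\circ)).$$
By Proposition 4.1 and Lemma 2.1, $\log\kappa$ is tight. A sequence of environments with scales $n_j\to\infty$ is called *regular* if:

- **(a)** $\liminf_j\kappa(n_jx,n_jr)>0$ for all rational $x$ and $r>0$;
- **(b)** for each $R>0$, $\ \lim_{r\to0}\liminf_j\inf_{|x|\le1/R}\sum_{i:\,r\le2^{-i}\le R}\kappa(n_jx,n_j2^{-i})=\infty$.

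**Lemma 4.2.** *For each $\varepsilon>0$ there are events $\mathcal G_n^\varepsilon$ of probability at least $1-\varepsilon$ such that every sequence of environments chosen in $\mathcal G_{n_j}^\varepsilon$ is regular.*

*Proof.* The variables $\kappa$ at dyadic radii are independent. For $\kappa_0$ small, the probability that half of $N$ of them are below $\kappa_0$ is at most $8^{-N}$. The same holds for slightly thinner annuli, which allows a union bound over a grid of $C(R)4^N$ centres. Intersect countably many such events, together with those required by (a), with summable failure probabilities. ∎

We will use the following barrier. Let $\gamma$ be a simple black path crossing $B(x,2r)\setminus B(x,r)$. Slit the annulus along $\gamma$, wire the two sides of the slit, and make both circles free. Let $H^\gamma$ be the Dobrushin function of this topological rectangle.

It vanishes on both circles, and $H^\gamma(B)\ge\kappa(x,r)$ by (2.1) and (2.5). The ascending path from $B$ to $A$, closed up along $\gamma$, is a black circuit $\Gamma$ around $B(x,r)$ with
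$$H^\gamma\ge\kappa(x,r)\quad\text{on }\Gamma.\tag{4.5}$$

**Lemma 4.3.** *Let $H$ be a primitive and $\kappa=\kappa(x,r)$.*

1. *If $H$ is defined on $B(x,2r)$, then $\operatorname{osc}_{B(x,2r)}H\ge(1+c\kappa)\operatorname{osc}_{B(x,r)}H$.*
2. *Let $H$ be defined on a discrete domain, and let $\Omega'$ be a component of its intersection with $B(x,2r)$. Assume that $\Omega'$ touches only one arc, that this arc enters $B(x,r)$, and that $H=0$ on it. Then $\max_{\Omega'}|H|\ge(1+c\kappa)\max_{\Omega'\cap B(x,r)}|H|$.*

*Proof.* We first prove a claim. Suppose a primitive $\tilde H$ is non-negative on $\Omega'$, and at least $1$ both on the arcs touching $\Omega'$ and on $\gamma\cap\Omega'$. Then every descending path crossing the annulus in $\Omega'$ starts from a value at least $c\kappa$.

Indeed, $\sin^2\theta_0\,H^\gamma-\tilde H$ has no positive maximum, by the proof of Lemma 2.2. That proof could only fail in two places. One is a black vertex next to a free arc, where $\tilde H\ge1$. The other is a white vertex descending across $\gamma$, where $\tilde H\ge\sin^2\theta_0$ by (2.4). Neither can be a positive maximum. So $\tilde H\ge c\kappa$ on $\Gamma\cap\Omega'$, and (2.4) at the step crossing $\Gamma$ proves the claim.

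For 1, let $\gamma$ be an ascending path from a maximiser in $B(x,r)$. Let $\tilde H$ be the increasing affine function of $H$ which equals $1$ at that maximiser and has minimum $0$ on $B(x,2r)$. Apply the claim to a descending path from a minimiser in $B(x,r)$.

For 2, let $\gamma$ follow the arc if it is wired, or its black neighbours if it is free. A descending path from a negative value cannot end on the arc, so the claim controls the negative part of $H$. Exchanging colours controls the positive part. ∎

Along a regular sequence, bounded primitives are therefore asymptotically equicontinuous at scale $n_j$. This holds in the bulk, and up to each arc away from its endpoints.

## 5. Flat embeddings

A sequence of proper $s$-embeddings $\mathcal S_j$ is *flat on* an open set $U$ if it eventually covers each compact subset of $U$, and $\mathcal Q_j\to0$ locally uniformly on $U$. Since $|\nabla\mathcal Q_j|=1$ on every triangle, the diameters of the quads then tend to $0$ locally uniformly.

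Say that graphs drawn over $U$ with vanishing mesh have *enough solutions* if the following holds. At each point of $U$, every harmonic $2$-jet with non-zero gradient is the jet of a harmonic function which is, near that point, a uniform limit of primitives.

**Lemma 5.1.** *Flat sequences have enough solutions.*

The proof is given in the Appendix.

**Lemma 5.2.** *Assume there are enough solutions on $U$. Let $H_j\ge0$ be uniformly bounded primitives, on domains whose boundary in $U$ is free and carries the value $0$. Extend them by $0$. Then*
$$u(w)=\limsup_{j\to\infty,\ w'\to w}H_j(w')$$
*is subharmonic in $U$. In particular, continuous locally uniform limits of primitives are harmonic.*

*Proof.* Otherwise there is a quadratic polynomial $P$, with $\Delta P<0$ and invertible Hessian, such that $u-P$ has a strict local maximum at some point $w_0$.

We may assume $\nabla P(w_0)\ne0$, after replacing $P$ by a small translate. Indeed, suppose that for every small translate the local maximum were attained at its critical point. Then $|u(w)-u(w')|\le C|w-w'|^2$ near $w_0$. So $u$ would be constant there, contradicting $\Delta P<0$.

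Also $u(w_0)>0$, since otherwise $P$ would have a local minimum at $w_0$. Choose a harmonic $h=\lim H_j'$ with the gradient and the traceless Hessian of $P$ at $w_0$. Then $u-h$ has a strict local maximum at $w_0$. Along a subsequence, $H_j-H_j'$ violates Lemma 2.2 on the set of vertices near $w_0$ where $H_j>u(w_0)/2$.

The last assertion follows by adding constants and exchanging colours. ∎

We now show that a flat embedding of a regular environment cannot collapse. We consider two settings:

- the *plane setting*, where $U=\mathbb C$;
- the *strip setting*, where $U=\{|\operatorname{Re}w|<1\}$ and the lattice balls involved have their images in a fixed narrower strip.

**Lemma 5.3.** *Let $\mathcal S_j$ be flat in one of these settings and defined on $B(x_j,2r_j)$. Assume $\inf_j\kappa(x_j,r_j)>0$.*

1. *If black paths $\gamma_j$ cross the annuli and $\mathcal S_j(\gamma_j)$ converges to a point, then so does $\mathcal S_j(B(x_j,r_j))$.*
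2. *In the strip setting, if $\mathcal S_j(x_j)$ is bounded, then so is $\mathcal S_j(B(x_j,r_j))$.*

*Proof.* Extend $H^{\gamma_j}$ by $0$, and let $u$ be its upper limit in the $\mathcal S$-plane.

For 1, $u$ is bounded and subharmonic on the punctured plane, so it equals a constant $c_0$ there. If the inner balls do not shrink, neither do the circuits $\Gamma_j$ around them. Then $c_0>0$ by (4.5).

In that case, choose a subpath of the inner free circle whose image has a fixed small diameter, attained by its endpoints, and stays away from the puncture. This image lies between the perpendiculars through its endpoints. Along a subsequence, it therefore cuts a fixed open rectangle into two sides, each containing a fixed disc.

Restrict $H^{\gamma_j}$ to either side. By Lemma 5.2, both upper limits are subharmonic in the rectangle. They are at most $c_0$ and vanish on a disc, so both are everywhere less than $c_0$. But their maximum is $c_0$, a contradiction.

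For 2, let $\gamma_j$ follow the preimage of a horizontal segment from $\mathcal S_j(x_j)$. Then $u$ is bounded, subharmonic off a segment, and zero outside the strip. So $u$ tends to $0$ at infinity. The circuits $\mathcal S_j(\Gamma_j)$ meet $\mathcal S_j(\gamma_j)$, so (4.5) forces them to stay bounded. ∎

**Proposition 5.4.** *Take a regular sequence and an open ball $B$. Let $\mathcal S_j$ be flat in one of the two settings and defined on $n_j\cdot3B$, where $3B$ is the concentric ball of triple radius. Assume that the sets $\mathcal S_j(n_jB)$ are bounded, with diameters bounded below.*

*Then along a subsequence $\mathcal S_j(n_j\,\cdot)$ converges locally uniformly on $B$ to a continuous injection $\mathcal S$. If $h$ is a locally uniform limit of primitives on an open subset of $B$, then $h\circ\mathcal S^{-1}$ is harmonic.*

*Proof.* The functions $H_X,H_Y,H_{X+Y}$ have bounded oscillation on $n_jB$. So Lemma 4.3 gives a continuous limit.

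Suppose $\mathcal S(p)=\mathcal S(q)$ with $p\ne q$. The preimage of the segment $[\mathcal S_j(n_jp),\mathcal S_j(n_jq)]$ yields a macroscopic black path whose image shrinks to a point. By Lemma 5.3 and (a), the image of a small ball around $p$ shrinks too.

That ball contains crossings of smaller annuli centred near its boundary, so the collapse spreads. After finitely many steps it covers $\overline B$, which contradicts the lower bound on diameters. The last assertion follows from Lemmas 5.1 and 5.2. ∎

## 6. Self-averaging at every disorder strength

A *lens* is, after a rotation, a domain $D=\{f_-(x)<y<f_+(x)\}$. Here $f_\pm$ are Lipschitz functions on $\mathbb R$, with $f_-<f_+$ on a bounded open interval and $f_-=f_+$ elsewhere. The upper arc is wired and the lower one is free.

Let $D^*$ be the same domain with the roles of the arcs exchanged. Let $H_{D,n}(p)$ be the Dobrushin function of a discretisation of $nD$, evaluated at a black vertex nearest to $np$. The next proposition is the core of the paper.

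**Proposition 6.1.** *For every lens $D$ and every $p\in D$,*
$$\lambda_n:=\frac1n\,\mathbf E\sum_z\partial_zH_{D,n}(p)\longrightarrow0.$$

*Proof.* Suppose that $\lambda_n\ge\lambda>0$ for all $n$ in an infinite set $\mathcal N$. Constants may now depend on $\lambda,D,p$.

**Step 1: Fluctuations at the scales of $\mathcal N$.** The variable $F_\ell=H_{D,\ell}(p)+H_{D^*,\ell}(p)$ is increasing in $O(\ell^2)$ angles. The law is non-constant, so Lemma 2.3 gives $\operatorname{Cov}(F_\ell,\sum_z\theta_z)\ge c\ell\lambda_\ell$, the sum running over these angles. By Cauchy–Schwarz, as in [CCFS], $\operatorname{Var}F_\ell\ge c$ for $\ell\in\mathcal N$. Hence $\mathbf P(|F_\ell-1|>\eta)\ge\eta$ for some $\eta>0$.

Fix a large $K$, and $cK^2$ disjoint translates of $\overline D$ in $B(0,K)$. Call a quad $z$ *$\ell$-quiet* if $|F_\ell-1|\le\eta$ for all these translates, with the origin moved to a black vertex of $z$. By independence,
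$$\mathbf P(z\text{ is }\ell\text{-quiet})\le(1-\eta)^{cK^2}\qquad\text{for large }\ell\in\mathcal N.\tag{6.1}$$
We will contradict this by a lower bound that does not depend on $K$.

**Step 2: A positive fraction of non-degenerate quads.** Take $n\in\mathcal N$ and apply Proposition 3.1 to $\tau=H_{D,n}(p)$. The angles are made generic by a perturbation small enough to be negligible in what follows.

No edge far from the boundary and from $np$ is removed. Indeed, such an edge lies on a simple path from $np$ to the wired arc, and $\tau=\prod\tanh^2J_z$ when only the edges of this path are kept.

Call $z$ *fat* if $|W_z|\ge c_0/n$ and $|x_z|^2+|y_z|^2\le1/(c_0n)$. By property 3, the other quads contribute at most $Cc_0n$ to $\sum_z|W_z|$. So for $c_0$ small, the mean number of fat quads is at least $5c_1n^2$, for some $c_1>0$. The images of a fat quad under $\mathcal S$ and $T$ have diameter and inradius of order $1/n$.

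For a small $c_2>0$, call a fat quad $z$ *good* if:

- it is at distance at least $c_2n$ from $np$ and from $\partial(nD)$;
- its $T$-image is at distance at least $c_2$ from the sides of both triangles;
- fat quads of its region cover a fraction at least $c_2$ of every disc of radius at most $1$ centred at $\mathcal S(z)$.

Each condition discards $O(c_2n^2)$ fat quads. For the third, this follows from the Besicovitch covering theorem. So the mean number of good quads is at least $4c_1n^2$. By properties 1 and 2, the image of the region of a good quad contains a disc of fixed radius around $\mathcal S(z)$.

Say that $\mathcal Q$ is *$\delta$-flat at $(z,d)$* if it is within $\delta d$ of an affine function on $B(\mathcal S(z),d/\delta)$. Suppose this holds at a good quad, with $\delta$ small and $d\ge c/n$. On a fat quad, $\mathcal Q$ is at distance at least $c/n$ from every affine function, so $d\ge c/(\delta n)$. Now average $\nabla\mathcal Q$ over $B(\mathcal S(z),d)$, using (2.7) and the third condition. This shows that the affine function has slope at most $1-c_3$, where $c_3>0$ does not depend on $\delta$ or $K$.

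**Step 3: Flat implies quiet.** Put $d_\ell(z)=\operatorname{diam}\mathcal S(B(z,K\ell))$ and fix $\varepsilon\ll c_1$. We claim that there are $\delta>0$ and $\ell_0$ such that $z$ is $\ell$-quiet whenever:

- $\ell\ge\ell_0$, and the environment seen from $z$ lies in $\mathcal G_\ell^\varepsilon$;
- the region of $z$ contains $B(z,3K\ell)$, and its image contains $B(\mathcal S(z),d_\ell(z)/\delta)$;
- $\mathcal Q$ is $\delta$-flat at $(z,d_\ell(z))$, with slope at most $1-c_3$.

Otherwise, take counterexamples with $\delta\to0$ and $\ell\to\infty$. Recentre, divide by $d_\ell(z)$, and apply a bounded Lorentz transformation that makes the affine function vanish. The resulting sequence is flat on $\mathbb C$, and Proposition 5.4 applies on $B(0,K)$.

On each translate of $D$, any subsequential limit of $H_{D,\ell}+H_{D^*,\ell}$ is bounded, and harmonic in the coordinate $\mathcal S$. By Lemma 4.3, it equals $1$ on the boundary except at two points. So it is identically $1$, which proves the claim.

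**Step 4: Most scales are flat.** Extend $\mathcal Q$ from each region to a $1$-Lipschitz function on the plane. We use quantitative differentiation [Dor]: for a $1$-Lipschitz function, the number of dyadic ranges of $d\le1$ in which $\delta$-flatness fails at a point has integral at most $C(\delta)$ over any fixed ball.

Fat quads have area at least $c/n^2$. So, after discarding $c_1n^2$ of them, every good quad has at most $N=N(\delta)$ such ranges.

Choose $\ell_0\le\ell_1\ll\dots\ll\ell_{2N}$ in $\mathcal N$, and then $n\in\mathcal N$ much larger. On $\mathcal G_n^\varepsilon$, equicontinuity of $H_X$ shows that a ball of radius $cn$ around any good quad lies in its region. Equicontinuity of $\mathcal S$ on this ball then makes all the $d_{\ell_i}(z)$ as small as we wish. This gives the second condition of Step 3.

Apply Lemma 4.3 to $H_X,H_Y,H_{X+Y}$. If the $\ell_i$ are sufficiently separated, then $d_{\ell_i}(z)\le d_{\ell_{i+1}}(z)/4$ for all $i$, outside an event of probability $\varepsilon$. In that case $\mathcal Q$ is $\delta$-flat at $(z,d_{\ell_i}(z))$ for at least half of the indices.

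Averaging over $i$ and using Step 3, we find an $i$ for which the mean number of $\ell_i$-quiet quads in $nD$ is at least $c_1n^2$. Since $c_1$ does not depend on $K$, this contradicts (6.1) for $K$ large. ∎

**Proposition 6.2.** *Fix countably many lenses. Every sequence of scales has a subsequence along which, for each of these lenses, $H_{D,n}$ converges in probability to a deterministic continuous function $h_D$. The convergence is locally uniform on $\overline D$ minus the two marked points.*

*The limits are covariant under translations and quarter turns, are non-decreasing in $y$, and satisfy $h_{D^*}=1-h_D$.*

*Proof.* Let $F=H_{D,n}(p)$. As in [BKS], let $\bar F$ be the average of $F$ over all colour-preserving shifts of the environment of length at most $\varepsilon n$. Write $\operatorname{osc}_z$ for the oscillation in $\theta_z$. By Lemma 2.3, (3.1) and Proposition 6.1,
$$\sum_z\mathbf E(\operatorname{osc}_z\bar F)^2\le C,\qquad\sum_z(\mathbf E\operatorname{osc}_z\bar F)^2\le C\lambda_n^2/\varepsilon^2\to0.$$

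Write each angle as an increasing function of a uniform variable, expanded in binary digits. Flipping the $i$-th digit changes $\bar F$ by at most $\operatorname{osc}_z\bar F$. By monotonicity, the change is at most $2^{1-i}\operatorname{osc}_z\bar F$ on average over that variable. So the differences $\nabla_\iota\bar F$ in the digits satisfy $\sum\|\nabla_\iota\bar F\|_2^2\le C$ and $\sum\|\nabla_\iota\bar F\|_1^2\to0$. Talagrand's inequality [Tal],
$$\operatorname{Var}\bar F\le C\sum_\iota\frac{\|\nabla_\iota\bar F\|_2^2}{\log\big(e\|\nabla_\iota\bar F\|_2/\|\nabla_\iota\bar F\|_1\big)},$$
gives $\operatorname{Var}\bar F\to0$.

By Lemma 2.2 and the Lipschitz condition on the arcs, for $|\zeta|\le\varepsilon$ and any discretisation,
$$H_{D+iC\varepsilon,n}(p)\le H_{D+\zeta,n}(p)\le H_{D-iC\varepsilon,n}(p).$$
By translation invariance and equicontinuity, the means of the two extreme terms are close when $\varepsilon$ is small and $n$ is large. Hence $\lim_{\varepsilon\to0}\limsup_n\mathbf E|\bar F-F|=0$, and $\operatorname{Var}F\to0$.

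The same inequalities give monotonicity in $y$ and independence of the discretisation. Equicontinuity gives locally uniform subsequential limits. The symmetries follow from those of $\mathbf P$, and the last identity follows from self-duality. ∎

## 7. Conformal invariance of the random bond model

### 7.1. A flat embedding of the strip

Consider the trapezoids
$$D^+_{L,b}=\{0<y<\min(b,L-|x|)\},\qquad D^-_{L,b}=\{\max(0,|x|-L+b)<y<b\},$$
with integer $L$ and rational $b\le1$. Denote their Dobrushin functions at scale $n$ by $H^\pm_{L,b}$. We work along a subsequence given by Proposition 6.2.

For $b=1$, Lemma 2.2 shows that the limits are monotone in $L$. It also shows that a horizontal translate is squeezed between two members of the family. As $L\to\infty$, they therefore converge to functions $h^-(y)\le h^+(y)$ of $y$ alone. These are non-decreasing. By Lemma 4.3 they are continuous and go from $0$ to $1$.

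**Lemma 7.1.** *One has $h^+=h^-$.*

*Proof.* Let $o$ be a black vertex next to the middle of the bottom side, and let $G_R=n([-R,R]\times[0,b])$. Set $R=L-b$. By (2.5) and Lemma 2.1,
$$m_{G_R}(o,\text{top})\le H^-_{L,b}(o)^{1/2}\le H^+_{L,b}(o)^{1/2}\le m_{G_R}(o,\text{top})+m_{G_R}(o,\text{sides}).$$

The series bound gives $m_{G_R}(o,\text{sides})\le\varepsilon_L\,m_{G_1}(o,\text{sides})$. By Proposition 4.1, $\varepsilon_L\to0$ in probability, uniformly in $n$.

Let $I$ be the right quarter of the bottom of $G_1$. Lemma 2.1 gives
$$m_{G_1}(o,\text{top})\ge m_{G_1}(o,\text{right})\,m_{G_1}(I,\text{top}).$$
The logarithm of the last factor is tight, by (2.1) and Proposition 4.1. The left side of $G_1$ is treated in the same way. So $H^+_{L,b}(o)/H^-_{L,b}(o)\to1$ in probability as $L\to\infty$, uniformly in large $n$.

Now take $L'\gg L$ and $n$ large. With high probability, Lemma 2.2 applied in $D^\mp_{L,b}$ gives
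$$(h^+(b)-\varepsilon)H^-_{L,b}(o)\le H^+_{L',1}(o),\qquad H^-_{L',1}(o)\le(h^-(b)+\varepsilon)H^+_{L,b}(o).$$
For the first inequality, the vertices next to the top side satisfy the comparison trivially and are left out of $V$. Combining these bounds gives $h^+(b)\le h^-(b)$. ∎

Write $h=h^\pm$. Let $R$ be a rectangle of $\mathbb Z^2$. Let $X$ be its Dobrushin solution with wired top, free bottom, and one marked corner on each vertical side. Let $Y$ be the solution with the opposite boundary conditions, both marked corners being moved one step counterclockwise.

**Lemma 7.2.** *The pair $(X,Y)$ defines a proper $s$-embedding of $R$. The function $\operatorname{Im}\mathcal S$ is monotone along each of the two boundary arcs.*

*Proof.* Follow the $2N$ corners of $\partial R$, lifted through the inside of $R$. By (2.5), $X$ and $Y$ do not vanish on them.

Between two consecutive corners, $X$ changes sign exactly when their common vertex is interior for its boundary conditions; see Step 2 in Proposition 3.1. The same holds for $Y$. So $X$ and $Y$ change sign alternately, $N-1$ times each, and at two vertices neither does. Thus $\arg\mathcal X$ turns by $\pm(N-1)\pi$, and every non-trivial combination of $X$ and $Y$ has at least $N-1$ strict sign changes along $\partial R$.

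The rectangle has $N-1$ more quads than interior vertices. So any nowhere vanishing solution close to such a combination changes sign exactly once at each interior vertex.

If $W_z=0$, some combination vanishes on $z$. The values of a solution at the four corners of an interior vertex of $z$ can be prescribed freely. A small perturbation would then have three sign changes at that vertex, which is impossible.

So all $W_z\ne0$, and $\arg\mathcal X$ turns monotonically by $\pm\pi$ around each interior vertex. Hence the $W_z$ have a common sign and $\mathcal S$ is a local homeomorphism.

Along $\partial R$, the increments of $\operatorname{Im}\mathcal S$ are $\pm2XY$ with alternating signs. The sign of $XY$ also alternates, except at two vertices. This gives the monotonicity. The boundary curve therefore winds at most once around any point, so $\mathcal S$ is injective. ∎

### 7.2. Identification of the limit

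**Proposition 7.3.** *For every lens $D$, $H_{D,n}$ converges in probability, locally uniformly, to the harmonic measure of the wired arc.*

*Proof.* It suffices to show that every subsequential limit $h_D$ is harmonic.

**Step 1: A flat sequence.** Let $L_n\to\infty$ slowly. Keep the environment on $\{|x|\le5L_nn\}$ and repeat it periodically in $x$. Each horizontal translate of $nD^\pm_{L_n,1}$ sees i.i.d. angles. So with high probability, for all integer translates, the functions $H^\pm_{L_n,1}$ are within $o(1)$ of $h$ on their central part, and the dual ones are within $o(1)$ of $1-h$.

Fix a regular sequence of such environments. Require also that the Dobrushin functions of all rational translates and quarter turns of $D$ converge to their limits.

Apply Lemma 7.2 to $R=[-M,M]\times[0,n]$. By Lemma 2.2, $H_X$ and $H_Y$ are squeezed between the functions of the trapezoids. So, at distance more than $L_nn$ from the two ends,
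$$\mathcal Q=1+o(1),\qquad\operatorname{Re}\mathcal S=2h(y/n)-1+o(1).$$

For fixed $n$, one has $|X|,|Y|\le1$ everywhere and $|X|,|Y|\ge c(n)$ on the long sides. Normalise $\operatorname{Im}\mathcal S$ to vanish at a point near the centre. As $M\to\infty$, the images of the two ends escape to $\pm i\infty$. Choosing $M=M(n)$ large and subtracting $1$ from $\mathcal Q$, we obtain a flat sequence on the strip.

**Step 2: Linearity and symmetry.** Choose a ball $B$, with centre $q$, on which $h$ is non-constant and such that $0<h<1$ on $\overline{3B}$. Take the normalisation point to be $nq$. By Lemma 5.3, Proposition 5.4 applies to $B$.

So all translates and quarter turns of $h_D$ are harmonic in one common coordinate $\mathcal S$, wherever they are defined in $B$. The same holds for any mollification $\tilde h$ of $h_D$. For each $p$, the function
$$w\mapsto\sum_{j=0}^3\tilde h\big(p+i^j(w-q)\big)=4\tilde h(p)+\Delta\tilde h(p)\,|w-q|^2+o(|w-q|^2)$$
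therefore has no strict local extremum at $q$. Hence $\Delta\tilde h(p)=0$. ∎

*Proof of Theorem 1.1.* Suppose the theorem fails. Then there is a regular sequence of environments, with rectangles $Q_j\in\mathcal R^\varepsilon_{n_j}$ on which the error is bounded below. By Proposition 7.3, we may assume that the Dobrushin functions of all circular lenses with rational parameters converge along this sequence.

Up to real affine maps, their limits are the functions $f=\arg\frac{w-a}{w-b}$. For these,
$$\partial_wf=\frac1{2i}\Big(\frac1{w-a}-\frac1{w-b}\Big),\qquad\frac{\partial_w^2f}{\partial_wf}=-\frac1{w-a}-\frac1{w-b}.$$
Taking $a,b$ close to $w$ and nearly opposite, we can prescribe the direction of the gradient and the second ratio. So the Euclidean drawing has enough solutions.

Transport the Dobrushin function of $Q_j$ to $\mathbb H$. Along a subsequence, $\xi(Q_j)\to\xi\in(0,1)$ and $\phi_{Q_j}(A\leftrightarrow B)^2\to\mu$. By Lemmas 4.3 and 5.2, the functions converge to a bounded harmonic function.

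The convergence is uniform up to the boundary, away from the marked points. Indeed, by the length–area lemma, a small conformal neighbourhood of a boundary point is cut off by a short cross-cut. By Beurling's estimate, every path from this cross-cut to another arc has diameter bounded below. Lemma 4.3 and (b) control the function on the cross-cut, and the maximum principle controls it behind.

So the limit is $\omega_A+\mu\,\omega_B$, where $\omega$ denotes harmonic measure. The ratio
$$\frac{\omega_A(\zeta)}{1-\omega_B(\zeta)}=\frac{\operatorname{Im}\operatorname{artanh}(\xi\zeta)}{\operatorname{Im}\operatorname{artanh}\zeta}$$
extends continuously to $[-1,1]$, with values $\xi(1-x^2)/(1-\xi^2x^2)\le\xi$.

If $\mu>\xi$, the limit is therefore bounded by a constant less than $\mu$ on a cross-cut closely surrounding $B$. But the ascending path from $B$ to $A$ meets this cross-cut with values at least $\mu-o(1)$. Hence $\mu\le\xi$.

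The dual rectangles give $\mu^*\le\xi^*$ in the same way. Both $(\sqrt\mu,\sqrt{\mu^*})$ and $(\sqrt\xi,\sqrt{\xi^*})$ solve $(1+x)(1+y)=2$, the first by (2.1) and the second because the cross-ratios $4\xi/(1+\xi)^2$ and $4\xi^*/(1+\xi^*)^2$ sum to $1$. So $\mu=\xi$, a contradiction. ∎

### 7.3. Convergence of the interfaces

*Proof of Theorem 1.2.* It suffices to treat a regular sequence of environments along which the supremum in Theorem 1.1 tends to $0$ for every $\varepsilon$. Map $\Omega_n/n$ onto $\mathbb H$, with free arc $\mathbb R_+$. The inverse maps converge uniformly, by Radó's theorem. Let $g_t$ be the Loewner maps of the interface and $\mathcal W_t$ its driving function.

**Step 1: An approximate martingale.** Stop the curve when $t$ or $|\mathcal W_t|$ reaches a fixed large $T$, and take $x\ge CT$. Wire a black cross-cut close to the image of $\{|\zeta-x|=\varepsilon\}$.

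Under the modified measure, the crossing probability of the remaining topological rectangle is a martingale. By Theorem 1.1 it equals $c\sqrt\varepsilon\,(M_t^x+o(1))$, uniformly as $n\to\infty$ and then $\varepsilon\to0$, where
$$M_t^x=\Big(\frac{g_t'(x)}{g_t(x)-\mathcal W_t}\Big)^{1/2}.$$

The modified and original measures can be coupled to agree outside the cluster of the small arc. By (b) and the series bound, this cluster is small with probability $1-o(1)$. So the laws of the stopped curves are close in total variation. Since $M^x$ is bounded, its conditional mean increments between stopping times tend to $0$ in probability under the original measure.

**Step 2: The driving function.** Stop each time $t$ has increased by $\eta^2$ or $\mathcal W$ has moved by $\eta$. With $Z=g_t(x)-\mathcal W_t$, Loewner's equation gives
$$\frac{\Delta M^x}{M^x}=\frac{\Delta\mathcal W}{2Z}+\frac3{8Z^2}\Big((\Delta\mathcal W)^2-\frac{16}3\Delta t\Big)+O(\eta^3).$$
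Use two well-separated values of $x$. With high probability, the conditional means of $\Delta\mathcal W$ and of $(\Delta\mathcal W)^2-\frac{16}3\Delta t$ are then $O(\eta^3)$. The Skorokhod embedding argument of [LSW, Section 3.3] shows that $\mathcal W$ converges in law, locally uniformly, to $\sqrt{16/3}$ times a Brownian motion.

**Step 3: Uniform convergence.** We use the criterion of Sheffield and Sun [SS, Theorem 1.1]. Simple curves converge uniformly in law to $\mathrm{SLE}_{16/3}$ if, for both orientations and for a dense set of interior points $\zeta$, their total radial capacities and radial driving functions seen from $\zeta$ converge jointly in law to those of the SLE.

Stop the curve when one of the two arcs has harmonic measure $\eta$ from $\zeta$. Up to that time, radial convergence follows from Step 2 by a change of coordinates. The conformal radius at $\zeta$ is bounded below in probability, uniformly in $\eta$, because $\mathrm{SLE}_{16/3}$ almost surely misses $\zeta$.

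At that time, a cross-cut of length $o(1)$ as $\eta\to0$ separates $\zeta$ from both the tip and $b$. On the side of $\zeta$, the boundary is either entirely free or entirely wired. To leave a fixed conformal neighbourhood of $b$, the curve needs an open path in the first case, and a dual-open path in the second, from this cross-cut to a macroscopic distance.

By monotonicity, the series bound and (b), this has probability $o(1)$. So the rest of the curve changes the radial capacity and the radial driving function by $o(1)$. The reversed interface is treated in the same way, and the criterion applies. ∎

## Appendix A. Proof of Lemma 5.1

Let $\mathcal S_j$ be flat and generated by $(X,Y)$. After a rotation tending to the identity, $X$ and $Y$ vanish nowhere.

On each quad, write an arbitrary solution as $Z=uX+vY$. A pair of functions $(u,v)$ on quads defines a solution if and only if
$$X(c)\,du+Y(c)\,dv=0\tag{A.1}$$
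across each corner $c$. With $F=u-iv$, one has
$$2\,d(H_{ZX}+iH_{ZY})=F\,d\mathcal S+\bar F\,d\mathcal Q,\qquad2\,dH_Z=\operatorname{Re}(F^2d\mathcal S)+|F|^2d\mathcal Q.\tag{A.2}$$
Suppose $F_j$ converges locally uniformly to a continuous $f$. The functions $\mathcal Q_j$ are $1$-Lipschitz and tend to $0$. So (A.2) shows that $f$ is holomorphic and that $H_Z\to\frac12\operatorname{Re}\int f^2dw$.

Constants and real multiples of admissible $F$ are admissible. The functions $f=\alpha\log(w-p)+\beta$, with $\alpha\in\mathbb R$ and $\beta\in\mathbb C$, realise every $1$-jet. It therefore suffices to obtain $\log(w-p)$ on a small annulus around $p$.

**Step 1: The backward walks.** Around a vertex, $X/Y=\cot\arg\mathcal X$ is monotone, except in the quad $z_0$ where $Y$ changes sign. Summation by parts shows that the circulation of $-(X/Y)\,du$ around the vertex is, up to a universal sign,
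$$\sum_{z\ne z_0}p_z\,(u(z)-u(z_0)),\qquad p_z>0.\tag{A.3}$$
Each quad plays the role of $z_0$ for exactly one vertex. So (A.1) can be solved locally for $v$ if and only if $u$ is harmonic for the walk with jump weights $p_z$. Exchanging $X$ and $Y$ gives a second walk, for which $v$ is harmonic.

These are the backward walks of [Che, Section 2.5]. A flat sequence locally satisfies $\mathrm{Lip}(\frac12,\delta_j)$ with $\delta_j\to0$, meaning that $|\Delta\mathcal Q|\le\frac12|\Delta\mathcal S|$ whenever $|\Delta\mathcal S|\ge\delta_j$.

Under this assumption alone, the walks have the uniform crossing property [CLR, Section 6.3]. That is, started near one end of a $3r\times r$ rectangle with $r\ge C\delta_j$, they reach the other end before leaving the rectangle with probability at least $c$. We use three standard consequences: bounded harmonic functions are equicontinuous, a walk started near a boundary circle exits nearby with high probability, and its winding in a fixed annulus has bounded mean.

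**Step 2: A Dirichlet problem.** Approximate the annulus by a union of quads bounded by two simple curves that follow its circles. Set $u=1$ inside the inner curve and $u=0$ outside the outer curve, and let $u$ be harmonic in between. Then (A.1) defines $v$ on the universal cover, with some period $P$.

Continue $v$ across each boundary corner by (A.1). Two consecutive boundary values differ by the circulation (A.3) at their common vertex. This circulation vanishes if $z_0$ lies in the annulus. Otherwise it has a fixed sign on each boundary curve, because $u(z_0)$ is an extreme value of $u$.

So the boundary values of $v$ are monotone along each curve. They therefore equal
$$\frac P{2\pi}\arg(w-p)+O(|P|)$$
on the outer curve, after fixing the additive constant, and the same expression plus a constant $D$ on the inner curve.

Along the second walk, $v$ remains a martingale up to the exit. Indeed, sum (A.1) by parts around a boundary vertex. If the circulation there is non-zero, $Y$ changes sign outside the annulus. The two adjacent boundary values then receive positive weights, whose sum is the exit probability. If the circulation is zero, these two values coincide.

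By optional stopping, $|v|\le CM$ on a fundamental domain, where $M=1+|P|+|D|$.

**Step 3: Passing to the limit.** Along a subsequence, $F_j/M_j$ converges to a holomorphic function $f$ on the cover. Suppose $M_j\to\infty$. Then $\operatorname{Re}f=0$, so $f$ is constant and $P_j/M_j\to0$. Hence $|D_j|/M_j\to1$, and $\operatorname{Im}f$ has different boundary values on the two circles. This is a contradiction.

So $M_j$ is bounded, and $F_j$ has holomorphic subsequential limits. Their real part equals $1$ on the inner circle and $0$ on the outer one. Up to a constant, each limit is thus the same non-zero real multiple of $\log(w-p)$. ∎
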